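# Lie-Trotter-Suzuki decompositions with polynomially many factors and nearly optimal cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Lie-Trotter-Suzuki decomposition approximates $\exp(tH)$, where $H$ is a sum of $n$ non-commuting terms, by a product of exponentials of single terms. The known constructions of order $p$ use a number of factors that is exponential in $p$, and a count of the order conditions suggests that this is unavoidable. We give a symmetric decomposition with real closed-form coefficients that solves all order conditions exactly with $\mathcal O(np^6)$ factors, and we show that $\Omega(np^2)$ factors are necessary. For unitary evolution over a long time $T$ with error $\varepsilon$, the best known number of factors at fixed $n$ is $\mathcal O(T\ell^{4/3}\log^2\ell)$, where $\ell=\log(T/\varepsilon)$. We reduce it to $\mathcal O(T\ell\log^4\ell)$. We also prove that every decomposition needs $\Omega(T\log(1/\varepsilon)/\log\log(1/\varepsilon))$ factors. Hence the exponent one of $\ell$ is optimal.

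*Keywords:* Lie-Trotter-Suzuki decomposition, splitting methods, order conditions, Hamiltonian simulation, lower bounds

## I. Introduction

Simulations of many-body dynamics rest on operator exponentials $e^{tH}$ that are too large to compute directly. Often $H=A_1+\dots+A_n$, where each $e^{tA_i}$ is cheap. One then uses a product [1]

$$U(t)=e^{c_1tA_{i_1}}e^{c_2tA_{i_2}}\cdots e^{c_mtA_{i_m}}=e^{tH}+\mathcal O(t^{p+1}),\tag{1}$$

whose cost is the number of factors $m$. Such decompositions appear in tensor network algorithms, digital quantum simulation, Monte Carlo methods, and geometric integration [2].

The recursions of Yoshida and Suzuki [3,4] reach any even order with $m\propto3^{p/2}$ and $m\propto5^{p/2}$, respectively. At low orders, numerical optimization does much better [5–8]. In particular, Barthel and Zhang [6] optimized decompositions for $n=2,3$ and $p\le6$. They also tabulated the minimum $m$ for each order, assuming that the constraints associated with different Hall basis elements are independent. This count grows exponentially with $p$.

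For unitary evolution over a time $T$ with error $\varepsilon$, Suzuki's recursion needs $Te^{\mathcal O(\sqrt\ell)}$ factors, where $\ell=\log(T/\varepsilon)$ [9]. Recently, Murota, Dai, and Koczor [10] lowered this to

$$\mathcal O\big((T\ell^{4/3}+\ell^2)\log^2\ell\big)\tag{2}$$

for fixed $n$. Ref. [11] reports a time-dependent extension. The bound (2) comes from an approximate cancellation in an auxiliary step size, rather than from a solution of the order conditions (1). Lower bounds for general simulation algorithms are linear in $T$ [9] and nearly linear in $\log(1/\varepsilon)$ [12]. They leave room for the additive cost $\mathcal O(T+\log(1/\varepsilon))$ that quantum signal processing attains with ancillas and block encodings [13].

Here, we bound the least number of factors from both sides. Let $m_p$ be the minimum for order $p$, and let $m(T,\varepsilon)$ be the minimum for time $T$ and error $\varepsilon$. We prove

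$$\Omega(np^2)\le m_p\le\mathcal O(np^6),\tag{3}$$

$$\Omega\Big(nT\,\frac{\log(1/\varepsilon)}{\log\log(1/\varepsilon)}\Big)\le m(T,\varepsilon)\le\mathcal O\big(n\,(T+\ell)\,\ell\,\log^3\ell\,\log\log\ell\big).\tag{4}$$

To our knowledge, Eq. (3) contains the first subexponential upper bound and the first superlinear lower bound on $m_p$. The two sides of Eq. (4) agree up to powers of $\log\ell$ whenever $\ell\le T\le\varepsilon^{-\mathcal O(1)}$. Both upper bounds use the polygon cancellation lemma of Ref. [10]. The lower bounds do not.

Section II fixes the setting and states that lemma. Section III gives the decompositions of exact order $p$ and compares them with the constraint count. Section IV treats long times, and Sec. V proves the lower bounds. Section VI discusses limitations and open questions.

## II. Decompositions and polygon cancellation

### A. Considered decompositions and cost measures

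The coefficients $c_j$ are real and do not depend on the operators $A_i$, and $n\ge2$. A decomposition has *order* $p$ if Eq. (1) holds as an identity of formal power series in non-commuting indeterminates.

The cost $m(T,\varepsilon)$ is the least $m$ for which some decomposition satisfies $\|U(T)-e^{TH}\|\le\varepsilon$ for all skew-Hermitian matrices, of any dimension, with

$$\textstyle\sum_i\|A_i\|\le1.\tag{5}$$

Here the coefficients may depend on $T$ and $\varepsilon$. We take $T\ge1$ and $\varepsilon$ below a small absolute constant. Norms of matrices are operator norms, and all implicit constants are absolute. Products are ordered from left to right with increasing index.

Our constructions are compositions of leapfrog factors

$$U_{\rm L}(\tau)=e^{\tau A_1/2}\cdots e^{\tau A_{n-1}/2}\,e^{\tau A_n}\,e^{\tau A_{n-1}/2}\cdots e^{\tau A_1/2},\qquad U_{\rm L}(-\tau)=U_{\rm L}(\tau)^{-1}.$$

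A product of $K$ leapfrog factors contracts to $m=2(n-1)K+1$ exponentials. Palindromic products of this kind are called type SL in Ref. [6].

### B. Polygon cancellation

**Lemma 1 (*Polygon cancellation*, Murota, Dai, and Koczor [10]).** Let $F(z)$ be a formal power series with non-commuting coefficients and invertible $F(0)$. For every integer $N\ge2$,

$$\prod_{j=1}^{2N-1}F\Big(z\sin^2\frac{\pi j}{2N}\Big)^{(-1)^{j+1}}=F(0)+\mathcal O(z^N).\tag{6}$$

Ref. [10] proves this for $F(0)=1$. The stated form follows by applying that case to $F(z)F(0)^{-1}$. The same nodes occur in Uhrig's dynamical decoupling [14].

One would like to insert $F(x^2)=U_{\rm L}(xt)^{1/x}$, for which $F(0)=e^{tH}$. But this is a product of leapfrog factors only for integer $1/x$, and the nodes in Eq. (6) do not have that form. Ref. [10] removes the obstacle approximately, using nonuniform time steps. The next section removes it exactly.

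## III. Decompositions of order $p$ with polynomially many factors

### A. Explicit coefficients

Let $p$ be a positive multiple of four. Other orders are covered by rounding up. Define

$$D(h):=\prod_{k=2}^p\frac{\sin(kh/2)}{k\sin(h/2)},\qquad\kappa:=1+\frac{p(p-1)}4,\tag{7}$$

and let $N$ be the smallest power of two that exceeds $\kappa p$. For $j=1,\dots,2N-1$, set

$$h_j:=\frac{\pi j}N,\qquad k_j:=\frac N{\gcd(j,N)},\qquad w_{j,i}:=D(h_j)\,\sin\frac{h_j}2\,\sin\Big(\big(i-\tfrac12\big)h_j\Big).\tag{8}$$

**Theorem 1 (*Exact order with polynomially many factors*).** For every $n$,

$$U(t):=\prod_{j=1}^{2N-1}\ \prod_{i=1}^{k_j}U_{\rm L}\big((-1)^{j+1}w_{j,i}\,t\big)=e^{tH}+\mathcal O(t^{p+1}).\tag{9}$$

This decomposition is of type SL, has $|w_{j,i}|\le1$, and consists of $K=(4N^2-1)/3<p^6/3$ leapfrog factors.

The idea is to let physical time be the cosine of an angle that advances in steps $h$. The angle has to reach $\pi$ only modulo $2\pi$. For every node $h_j$, it does so after an integer number of steps. The amplitude $D(h)$ cancels the small denominators that arise in the process.

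### B. Continuation in the angle

Consider the step sizes

$$\sigma(\psi,h):=\tfrac12D(h)\,[\cos\psi-\cos(\psi+h)].$$

With $q=e^{ih}$, we have

$$D=q^{-p(p-1)/4}\prod_{k=2}^p\frac{1-q^k}{k(1-q)},\qquad\sigma=\tfrac14D\,\big[(1-q)e^{i\psi}+(1-q^{-1})e^{-i\psi}\big].$$

So $D$ is an even trigonometric polynomial with $D(0)=1$ and $|D|\le1$. The function $\sigma$ has degree one in $\psi$ and degree $\kappa$ in $h$. As a Laurent polynomial in $q$, it is divisible by $q^k-1$ for all $1\le|k|\le p$. Furthermore,

$$\sigma(-\psi-h,h)=\sigma(\psi+h,-h)=-\sigma(\psi,h).\tag{10}$$

In the rest of this section, we compute modulo $t^{p+1}$.

**Lemma 2 (*Polynomial continuation*).** There is a series $g(\psi,h)=1+\sum_{d=1}^pt^dg_d(\psi,h)$ such that, for all real $\psi$ and $h$,

$$g(\psi+h,h)=g(\psi,h)\,U_{\rm L}\big(t\sigma(\psi,h)\big),\qquad g(0,h)=1.\tag{11}$$

Each $g_d$ is a trigonometric polynomial of degree at most $d$ in $\psi$ and at most $\kappa d$ in $h$, and it is even in each variable. Moreover, $g(\pi,0)=e^{tH}$.

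We solve Eq. (11) order by order, as in normal-form theory. Write $U_{\rm L}(\tau)=\sum_a\tau^aL_a$ and $g_0=1$. At order $t^d$, the equation reads

$$g_d(\psi+h,h)-g_d(\psi,h)=R_d(\psi,h):=\sum_{a=1}^dg_{d-a}(\psi,h)\,\sigma(\psi,h)^aL_a.\tag{12}$$

For irrational $h/\pi$, an $h$-periodic trigonometric polynomial is constant. For such $h$, Eq. (12) therefore has at most one trigonometric polynomial solution that vanishes at $\psi=0$. Identities obtained from this uniqueness extend to all $h$ by continuity.

Suppose that $g_1,\dots,g_{d-1}$ have been found, have the stated degrees, and are even in $\psi$. Put $G=\sum_{e<d}t^eg_e$. Suppressing the argument $h$,

$$X(\psi):=G(\psi)\,U_{\rm L}(t\sigma(\psi))\,G(\psi+h)^{-1}=1+t^dR_d(\psi)+\mathcal O(t^{d+1}).$$

Evenness of $G$ and Eq. (10) give $X(-\psi-h)=X(\psi)^{-1}$, and hence

$$R_d(-\psi-h)=-R_d(\psi).\tag{13}$$

In particular, $R_d$ has mean zero in $\psi$, so $R_d=\sum_{0<|k|\le d}R_{d,k}(q)\,e^{ik\psi}$. Then

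$$g_d(\psi,h):=\sum_{0<|k|\le d}\frac{R_{d,k}(q)}{q^k-1}\,\big(e^{ik\psi}-1\big)$$

solves Eq. (12) and vanishes at $\psi=0$. Every term of $R_d$ contains a factor $\sigma$, so each quotient is a Laurent polynomial in $q$. The exponents of $q$ in $R_{d,k}$ lie in $[-\kappa d,\kappa d]$, and exact division by $q^k-1$ keeps them in that range. By Eq. (13), $g_d(-\psi,h)$ also solves Eq. (12). Uniqueness shows that $g_d$ is even in $\psi$, which completes the induction. Being a polynomial identity, Eq. (11) holds also where $q$ is a root of unity.

Next, evaluate Eq. (11) at $(\psi+h,-h)$ and use Eq. (10). This shows that $g(\psi,-h)$ also satisfies Eq. (11), so $g$ is even in $h$.

Finally, differentiating Eq. (11) with respect to $h$ at $h=0$ gives $\partial_\psi g(\psi,0)=\tfrac12\sin\psi\;g(\psi,0)\,tH$. Thus $g(\psi,0)=e^{tH(1-\cos\psi)/2}$ and $g(\pi,0)=e^{tH}$. ∎

### C. Verification of the order conditions

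We now prove Theorem 1. By Lemma 2, we can write $g(\pi,h)=F(\sin^2\frac h2)$, where $F(0)=e^{tH}$ and the $t^d$ coefficient of $F(z)$ is a polynomial of degree at most $\kappa d$. This degree property is preserved by products, inverses, and rescalings of $z$. The left side of Eq. (6) is therefore a polynomial in $z$ of degree at most $\kappa p<N$. By Lemma 1, it is identically equal to $F(0)$. At $z=1$, we obtain

$$\prod_{j=1}^{2N-1}g(\pi,h_j)^{(-1)^{j+1}}=e^{tH}.\tag{14}$$

Since $N$ is a power of two and $0<j<2N$, the integer $j/\gcd(j,N)$ is odd. Hence $k_jh_j\equiv\pi\pmod{2\pi}$. Iterating Eq. (11) and using $\sigma((i-1)h_j,h_j)=w_{j,i}$ gives

$$g(\pi,h_j)=g(k_jh_j,h_j)=\prod_{i=1}^{k_j}U_{\rm L}(w_{j,i}t).$$

Equation (8) implies $w_{j,k_j+1-i}=w_{j,i}$. So the inverse of this product is obtained by changing the signs of all steps, and Eq. (14) becomes Eq. (9). Since also $k_{2N-j}=k_j$ and $w_{2N-j,i}=w_{j,i}$, the whole product is palindromic.

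For each $e=0,\dots,\log_2N$, exactly $N/2^e$ indices $j$ have $\gcd(j,N)=2^e$. Thus $K=\sum_e(N/2^e)^2=(4N^2-1)/3$. Finally, $N\le2\kappa p\le p^3/2$. ∎

### D. Comparison with the number of constraints

For type SL, the constraints correspond to the Hall basis elements of odd degree $k<p$ in the free Lie algebra with one generator in each odd degree [6]. Witt's formula gives their numbers as

$$d_k=\frac1k\sum_{j|k}\mu(j)\,\mathcal L_{k/j},$$

where $\mu$ is the Möbius function and $\mathcal L_k$ are the Lucas numbers. This reproduces the values $1,1,2,4,8,18,40$ of Ref. [6] and grows like $1.618^k/k$.

For $p=64$, Theorem 1 has $N=2^{16}$ and $K\approx5.7\times10^9$, whereas Yoshida's recursion uses $3^{31}\approx6.2\times10^{14}$ leapfrog factors. A palindromic composition of our length has about $2.9\times10^9$ parameters. Yet degree $61$ alone imposes $d_{61}\approx9.2\times10^{10}$ constraints, and all of them are satisfied. The constraint count is therefore not a lower bound on the number of factors. For large $p$, it overestimates the minimum exponentially.

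## IV. Nearly optimal decompositions for long times

For a prescribed error, the order conditions need not hold exactly. We build a block for a time $\Delta$ from Lemma 1 and apply this construction twice. The first application produces an accurate short step. That step allows the blocks of the second application to have length $\Delta\approx\ell$.

Let $0<r\le1/4$ and $\Delta\ge1$. We call a product $S(x)=\prod_iU_{\rm L}(w_ix)$ with real $w_i$ an *$(r,\Delta)$-step* if, for all matrices obeying Eq. (5) and all complex $|x|\le r$,

$$S(x)=e^{Z(x)},\qquad Z(x)=x\,\big(H+E(x)\big),\qquad\|E(x)\|\le1/\Delta,\tag{15}$$

where $E$ is analytic and even with $E(0)=0$.

For such a step, $S(-x)=S(x)^{-1}$ and $\|Z(x)\|\le2|x|$. Cauchy's estimate gives $\|Z'(x)\|\le4$ for $|x|\le r/2$. If the $A_i$ are skew-Hermitian and $x$ is real, then $Z(x)$ is the principal logarithm of a unitary and is skew-Hermitian. We will use that $\|e^{X+Y}\|\le e^{\|Y\|}$ for skew-Hermitian $X$.

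The leapfrog factor is a $(1/4,1)$-step. Indeed, the series of $\log U_{\rm L}(x)$ is majorized by that of $-\log(2-e^{|x|})$, which gives $\|E(x)\|<1$ for $|x|\le1/4$.

### A. Fractional powers of a step

The following lemma plays the role of the auxiliary-time circuits of Ref. [10]. Its step profile is the double-exponential map of Takahasi and Mori [15].

**Lemma 3 (*Fractional powers*).** Let $S$ be an $(r,\Delta)$-step, $0<x\le r/25$, and $0\le s\le1$. Let $\lambda$ exceed a sufficiently large absolute constant. Define

$$u(\zeta):=\tanh\sinh(\zeta/\lambda),\qquad M:=\lceil\lambda\log8\lambda\rceil,\qquad P(\zeta):=\prod_{j=-M}^MS\big(x\,u(j+\zeta)\big).$$

If (a) the $A_i$ are skew-Hermitian or (b) $x\le1/\lambda$, then $\|P(s/2)-e^{sZ(x)}\|\le e^{-\lambda}$.

To prove this, we first bound $u$ in the strip $|\operatorname{Im}\zeta|\le\lambda/2$. Write $\sinh(\zeta/\lambda)=a+ib$. If $|\operatorname{Re}\zeta|\le\lambda$, then $|b|\le\cosh1\,\sin\frac12<\pi/4$ and $|u|\le1$. Otherwise, $|a|\ge\sinh1\,\cos\frac12>1$ and $|u|\le\coth1$. So $u$ is analytic in the strip, with $|u|\le4/3$. From $1-u=(1+u)e^{-2(a+ib)}$ and the oddness of $u$, we get

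$$|u(\zeta)\mp1|\le3\,e^{-\sinh(|\operatorname{Re}\zeta|/\lambda)}\qquad\text{for }\pm\operatorname{Re}\zeta\ge0.\tag{16}$$

Now put $Z=Z(x)$, and consider $\Phi(\zeta):=e^{-\zeta Z}P(\zeta)e^{-\zeta Z}$ on the rectangle $-\frac14\le\operatorname{Re}\zeta\le\frac34$, $|\operatorname{Im}\zeta|\le\lambda/2$. We need three facts.

*Value at zero.* The factors $j$ and $-j$ of $P(0)$ are mutually inverse, so $\Phi(0)=1$.

*Growth.* By Eq. (16), $\sum_j|u(j+\zeta)\mp1|\le6\lambda+9\le7\lambda$, with the upper sign for $j\ge0$ and the lower sign for $j<0$. In case (a), $\|S(xu)\|\le e^{\|Z(xu)\mp Z\|}\le e^{4x|u\mp1|}$, and hence $\|P(\zeta)\|\le e^{28x\lambda}$. In case (b), each factor has norm at most $e^{3/\lambda}$, and hence $\|P(\zeta)\|\le e^{\mathcal O(\log\lambda)}$. Since $x\le1/100$, both cases give

$$\|e^{-\zeta Z}\|^2\,\|P(\zeta)\|\le e^\lambda.\tag{17}$$

*Approximate periodicity.* We have

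$$P(\zeta+1)=S\big(-xu(\zeta-M)\big)\,P(\zeta)\,S\big(xu(\zeta+M+1)\big).$$

On the left edge of the rectangle, the two outer factors equal $e^Z+\mathcal O(e^{-3\lambda})$, by Eq. (16) and $\sinh(M/\lambda)\ge3\lambda$. With Eq. (17), this yields $\|\Phi(\zeta+1)-\Phi(\zeta)\|=\mathcal O(e^{-2\lambda})$ on that edge.

For $\phi=s/2$, the residue theorem on the boundary of the rectangle gives

$$\Phi(\phi)-\Phi(0)=\frac1{2\pi i}\oint\Phi(\zeta)\,\frac{\pi\sin\pi\phi}{\sin\pi\zeta\,\sin\pi(\zeta-\phi)}\,d\zeta.$$

The kernel is 1-periodic and is $\mathcal O(e^{-2\pi|\operatorname{Im}\zeta|})$ on the contour. The horizontal edges contribute $\mathcal O(e^{\lambda-\pi\lambda})$. The two vertical edges together contribute $\mathcal O(e^{-2\lambda})$. Thus $P(\phi)=e^{\phi Z}\Phi(\phi)e^{\phi Z}=e^{sZ}+\mathcal O(e^{-2\lambda})$. ∎

### B. Blocks

**Lemma 4 (*One block*).** Let the integer $N$ exceed a sufficiently large absolute constant.

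(a) For any $(r,\Delta)$-step $S$, there is a product of $\mathcal O((\Delta/r+N)\,N\log N)$ factors $S(x_i)$ with real $x_i$ that lies within $e^{-N}$ of $e^{\Delta H}$ for all skew-Hermitian matrices obeying Eq. (5).

(b) There is a product of $\mathcal O(N^2\log N)$ leapfrog factors with real steps that lies within $e^{-N}$ of $e^H$ for all complex matrices obeying Eq. (5).

For the proof, set $\lambda=6N$. In case (a), take $x_0=r/25$. In case (b), take $S=U_{\rm L}$, $r=1/4$, $\Delta=1$, and $x_0=1/\lambda\le r/25$.

The function $F(x^2):=\exp[\Delta(H+E(x))]$ is analytic in $z=x^2$ for $|z|\le r^2$. In both cases, $\|F^{\pm1}\|\le e^2$ there. The product in Eq. (6) thus differs from $F(0)=e^{\Delta H}$ by at most $e^{4N}$ on this disk. By Lemma 1, the difference has a zero of order $N$ at $z=0$. With $x_j:=x_0\sin\frac{\pi j}{2N}$, the Schwarz lemma gives

$$\Big\|\prod_{j=1}^{2N-1}F(x_j^2)^{(-1)^{j+1}}-e^{\Delta H}\Big\|\le e^{4N}(x_0/r)^{2N}\le e^{-2N}.\tag{18}$$

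Write $(-1)^{j+1}\Delta/x_j=\nu_j+s_j$ with $\nu_j\in\mathbb Z$ and $0\le s_j<1$. The $j$th factor in Eq. (18) equals $S(x_j)^{\nu_j}e^{s_jZ(x_j)}$, and $\|S(x_j)^{\nu_j}\|\le e^3$. Replacing the fractional power according to Lemma 3 changes this factor by at most $e^{3-6N}$. By telescoping, the whole product changes by at most

$$2N\,(e^2+e^{3-6N})^{2N}\,e^{3-6N}=\mathcal O(Ne^{-2N}).$$

The total error is below $e^{-N}$ for large $N$. The number of steps is at most $\sum_j(\Delta/x_j+2M+2)$. Both counts now follow from $\sum_j1/\sin\frac{\pi j}{2N}=\mathcal O(N\log N)$ and $M=\mathcal O(N\log N)$. ∎

### C. Two-level construction

**Theorem 2 (*Upper bound for long times*).** With $\ell=\log(T/\varepsilon)$,

$$m(T,\varepsilon)=\mathcal O\big(n\,(T+\ell)\,\ell\,\log^3\ell\,\log\log\ell\big).$$

Let $N=\lceil\ell\rceil$. We first construct an accurate step. Lemma 4(b), with a parameter $N'$ in place of $N$, provides a product $V(x)=\prod_iU_{\rm L}(w_ix)$ of $\mathcal O(N'^2\log N')$ factors. Applying the lemma to the matrices $xA_i$ shows that

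$$\|V(x)-e^{xH}\|\le e^{-N'}\qquad\text{for all complex }|x|\le1.$$

The scalar case $A_1=1$, $A_{i>1}=0$ shows that $\gamma:=\sum_iw_i=1+\mathcal O(e^{-N'})$. Define

$$S(x):=V\big(x/(2\gamma)\big)\,V\big(-x/(2\gamma)\big)^{-1}.$$

This is a product of leapfrog factors with $S(-x)=S(x)^{-1}$ and $S'(0)=H$. On $|x|\le1/4$, it satisfies $S(x)=e^{xH}+\mathcal O(e^{-N'})$, so $\|S(x)-1\|\le1/2$ for large $N'$.

The logarithm is Lipschitz on that ball. Hence $Z=\log S$ is analytic and odd, and $\|Z(x)-xH\|=\mathcal O(e^{-N'})$. The maximum principle gives $\|E(x)\|=\mathcal O(e^{-N'})$ in Eq. (15). For a suitable $N'=\log N+\mathcal O(1)$, $S$ is therefore a $(1/4,\Delta)$-step for every $1\le\Delta\le N$. It contains $\mathcal O(\log^2N\log\log N)$ leapfrog factors.

Now divide $T$ into $R=\lceil T/N\rceil$ intervals of length $\Delta=T/R\in[1,N]$, and use Lemma 4(a) for each. All blocks are unitary, so the total error is at most $Re^{-N}\le Te^{-\ell}=\varepsilon$. The number of steps $S$ is $\mathcal O(RN^2\log N)$, and $RN\le T+N$. ∎

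*Discussion.* – If the first level is omitted, the exponent $4/3$ of Eq. (2) reappears. The Schwarz lemma gives $\|E(x)\|\le16|x|^2$ for the leapfrog factor, which is thus a $(1/(4\sqrt\Delta),\Delta)$-step. Lemma 4(a) with $R=\lceil T/N^{2/3}\rceil$ blocks then yields

$$m(T,\varepsilon)=\mathcal O\big(n\,(T\ell^{4/3}+\ell^2)\log\ell\big).$$

This improves Eq. (2) by a factor $\log\ell$ at all times. For $T\ge\ell$, Theorem 2 improves it by a factor $\ell^{1/3-o(1)}$.

## V. Lower bounds on the number of factors

It suffices to treat $H=A+B$. For larger $n$, choose $\lfloor n/2\rfloor$ disjoint pairs of terms. Setting all terms outside one pair to zero leaves a two-term decomposition, so the two-term bound applies to the factors of each pair separately.

Write $U(T)=\prod_{j=1}^me^{c_jTX_j}$ with $X_j\in\{A,B\}$. As in the figures of Ref. [6], this defines a staircase in the $(x,y)$ plane. It starts at $\mathbf r_0=0$ and moves from $\mathbf r_{j-1}$ to $\mathbf r_j$ by $c_jT$ in the $x$ direction if $X_j=A$, and in the $y$ direction if $X_j=B$. We compare the staircase with the diagonal through the functional

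$$\Lambda(f):=\sum_{j:\,X_j=B}\big[f(\mathbf r_j)-f(\mathbf r_{j-1})\big]-\int_0^T\partial_yf(s,s)\,ds.\tag{19}$$

An accurate decomposition makes $\Lambda$ small. It is thus a cubature rule in *two* variables, which requires many nodes.

### A. Decompositions of order $p$

**Theorem 3 (*Quadratic lower bound*).** For all $p\ge1$,

$$m_p\ge\lfloor n/2\rfloor\,\big(1+p(p+2)/8\big).$$

Set $T=1$ in Eq. (19), and let $f$ be a homogeneous polynomial of degree $k$ with $1\le k\le p$. Substitute the operators $A=\partial_x$ and $B=\partial_y+(\partial_yf)$, acting on polynomials, into Eq. (1). We have

$$(e^{\tau B}\varphi)(x,y)=e^{f(x,y+\tau)-f(x,y)}\,\varphi(x,y+\tau).$$

Apply both sides of Eq. (1) to the constant function $1$ and evaluate at the origin. The results are $e^{t^k\alpha}$ and $e^{t^k\beta}$, where $\alpha$ is the sum and $\beta$ the integral in Eq. (19). Comparing the $t^k$ terms gives $\alpha=\beta$. By linearity, $\Lambda$ vanishes on all polynomials of degree at most $p$.

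We now adapt the classical lower-bound argument for cubature nodes [16]. The first-order conditions give $\mathbf r_m=(1,1)$, so at most $m-1$ vertices lie off the diagonal. Let $d=\lfloor(p-1)/2\rfloor$, and suppose that $m-1<\binom{d+2}2$. Then a nonzero real polynomial $Q(x,y)$ of degree at most $d$ vanishes at all these vertices. After dividing out powers of $y-x$, we may assume that $Q(s,s)\not\equiv0$.

The polynomial $f=(y-x)Q^2$ has degree at most $p$ and vanishes at every vertex. Hence $\Lambda(f)=-\int_0^1Q(s,s)^2ds<0$, a contradiction. So $m\ge1+\binom{d+2}2\ge1+p(p+2)/8$. ∎

### B. Decompositions of prescribed accuracy

For a finite error, we need bounded operators and a quantitative test function. Given an integer $d\ge1$, define

$$J:=\Big\lceil\frac T{16\pi}\Big\rceil,\qquad\xi:=\frac{2\pi x}T,\qquad\chi:=\frac{y-x}{16d}.$$

For $k=1,2$, let $\mathcal H_k$ be the span of the plane waves $e^{i(a\xi+b\chi)}$ with integers $|a|\le k(J-1)$ and $|b|\le2kd$. The inner product is the average over $\xi$ and $\chi$, so these waves are orthonormal.

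**Lemma 5 (*Band-limited test functions*).** Suppose that a two-term decomposition with $m$ factors has error at most $\varepsilon\le1$ at time $T$ for all skew-Hermitian matrices obeying Eq. (5). Then every real $f\in\mathcal H_1$ satisfies

$$|\Lambda(f)|\le8\,(m+T)\sqrt\varepsilon\,\sup|f|.$$

To see this, normalize $\sup|f|=1$. Let $\Pi$ be the orthogonal projection onto $\mathcal H_2$, and let $V=\Pi f\Pi$, where $f$ acts by multiplication. Then $V$ is Hermitian with $\|V\|\le1$. On $\mathcal H_2$, consider

$$A=\partial_x,\qquad B_\eta=e^{-i\eta V}\,\partial_y\,e^{i\eta V},\qquad\eta\in\mathbb R.$$

These matrices are skew-Hermitian with norms at most $1/2$. Let $U_\eta$ be the decomposition evaluated on them, and let $W_\eta=e^{T(A+B_\eta)}$. By assumption, $\|U_\eta-W_\eta\|\le\varepsilon$ for all $\eta$.

Primes denote $\eta$ derivatives. Since $U_\eta$ is a product of fixed unitaries and at most $2m$ factors $e^{\pm i\eta V}$, we have $\|U''_\eta\|\le4m^2$. From $\|B'_\eta\|\le1$ and $\|B''_\eta\|\le2$, Duhamel's formula gives $\|W'_\eta\|\le T$ and $\|W''_\eta\|\le T^2+2T$. Thus $\|U''_\eta-W''_\eta\|\le4(m+T)^2$. A central difference gives, for every $\eta>0$,

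$$\|U'_0-W'_0\|\le\varepsilon/\eta+2\eta\,(m+T)^2.$$

The minimum of the right side is below $3(m+T)\sqrt\varepsilon$. Therefore,

$$\|U'_0U_0^{-1}-W'_0W_0^{-1}\|\le3(m+T)\sqrt\varepsilon+T\varepsilon\le4(m+T)\sqrt\varepsilon.\tag{20}$$

At $\eta=0$, all exponentials are translations, and they commute with $\Pi$. The product rule and Duhamel's formula yield

$$U'_0U_0^{-1}-W'_0W_0^{-1}=i\,\Pi G\Pi,\qquad G(\mathbf r):=\Lambda\big(f(\,\cdot+\mathbf r)\big)\in\mathcal H_1.$$

Let $\varphi_k$ be the sum of all plane waves in $\mathcal H_k$. The vector $\varphi_2$ represents evaluation at the origin on $\mathcal H_2$, and $G\varphi_1\in\mathcal H_2$. Hence $\langle\varphi_2,G\varphi_1\rangle=G(0)\dim\mathcal H_1$. Since $\|\varphi_k\|^2=\dim\mathcal H_k$ and $\dim\mathcal H_2\le4\dim\mathcal H_1$, we get $|\Lambda(f)|=|G(0)|\le2\|\Pi G\Pi\|$. Equation (20) completes the proof. ∎

**Theorem 4 (*Time and precision costs multiply*).** There are absolute constants $c,\varepsilon_0>0$ such that, for all $T\ge1$ and $\varepsilon\le\varepsilon_0$,

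$$m(T,\varepsilon)\ge c\,n\,T\,\frac{\log(1/\varepsilon)}{\log\log(1/\varepsilon)}.$$

For a two-term decomposition with $m$ factors and error $\varepsilon$, choose

$$d:=\Big\lceil\frac{2(m+1)}J\Big\rceil,\qquad\varrho:=\frac1{64d^4},\qquad v:=\frac{\sin\chi}\varrho.$$

Consider the $Jd$-dimensional space of functions

$$Q=\sum_{b=0}^{d-1}Q_b(\xi)\,v^b,\qquad Q_b(\xi)=\sum_{a=0}^{J-1}Q_{ab}\,e^{ia\xi},$$

equipped with the Euclidean inner product of the coefficients $Q_{ab}$. The functions that vanish at $\mathbf r_0,\dots,\mathbf r_m$ form a subspace of dimension at least $Jd/2$. Collect an orthonormal basis of this subspace into one vector-valued function $\mathbf Q=\sum_b\mathbf Q_b(\xi)\,v^b$.

The functional $Q\mapsto Q_b(\xi)$ has norm $\sqrt J$, so Bessel's inequality gives $|\mathbf Q_b(\xi)|^2\le J$ for all $b$ and $\xi$. The $\xi$ averages of $|\mathbf Q_b|^2$ sum to the dimension of the subspace. So for some index $b_*$, the average of $|\mathbf Q_{b_*}|^2$ is at least $J/2$. Define

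$$\mathbf R:=\sum_{b\ge b_*}\mathbf Q_b(\xi)\,v^{b-b_*},\qquad f:=v\,|\mathbf R|^2/J.$$

The function $f$ is real, belongs to $\mathcal H_1$, and satisfies $\sup|f|\le d^2\varrho^{1-2d}$.

At every vertex, $|f|\le d^2$. If $|v|\le1$ there, this follows from $|\mathbf R|\le d\sqrt J$. If $|v|>1$, the condition $\mathbf Q=0$ gives $\mathbf R=-\sum_{b<b_*}\mathbf Q_bv^{b-b_*}$, and hence $|\mathbf R|\le d\sqrt J/|v|$. The sum in Eq. (19) therefore has modulus at most $2md^2$.

On the diagonal, $v=0$, and $\xi$ runs through one full period. Thus

$$\int_0^T\partial_yf(s,s)\,ds=\frac1{16d\varrho J}\int_0^T\big|\mathbf Q_{b_*}(2\pi s/T)\big|^2ds\ge\frac T{32d\varrho}=2Td^3.$$

Since $J\le T$, we have $m\le Td/2$ and $m+T\le3Td/2$. Consequently, $|\Lambda(f)|\ge Td^3$, and Lemma 5 gives

$$Td^3\le12\,Td^3\sqrt\varepsilon\,\varrho^{1-2d}.$$

This implies $\sqrt\varepsilon\ge\varrho^{2d}$, that is, $\log(1/\varepsilon)\le4d\log(64d^4)$. Hence $d=\Omega(\log(1/\varepsilon)/\log\log(1/\varepsilon))$. The definition of $d$ gives $m+1>J(d-1)/2\ge T(d-1)/(32\pi)$, which proves the theorem for sufficiently small $\varepsilon_0$. ∎

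## VI. Discussion

The least number of factors in a Lie-Trotter-Suzuki decomposition of order $p$ grows polynomially, with an exponent between two and six. The upper bound is attained by the explicit symmetric composition (9), whose coefficients are the same for every $n$. It applies in particular to the two- and three-term partitions of lattice models in Ref. [6].

For unitary evolution with $\ell\le T\le\varepsilon^{-\mathcal O(1)}$, Theorems 2 and 4 give

$$m(T,\varepsilon)=nT\,\ell^{\,1+o(1)}.$$

So the exponent $4/3$ in Eq. (2) can be lowered to one and no further. In particular, no decomposition with operator-independent coefficients achieves the additive scaling of quantum signal processing. The lower bound does not cover formulas tailored to particular operators, randomized schemes, or linear combinations of products [17].

These results are asymptotic. Already at $p=4$, Eq. (9) lists 1365 leapfrog factors, and the optimized schemes of Refs. [5–8] remain the right choice at practical orders. Theorem 2 is stated in terms of operator norms and does not improve the circuit depth obtained in Ref. [10] for extensive lattice Hamiltonians.

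Three questions remain open: the true growth exponent of $m_p$, the need for the term $\ell^2$ at short times, and whether $\log(1/\varepsilon)$ can be replaced by $\log(T/\varepsilon)$ in Theorem 4.
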